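\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bC{{\mathbb C}}
\def\bE{{\mathbb E}}
\def\bP{{\bf P}}
\def\cA{{\mathscr A}}
\def\cC{{\mathscr C}}
\def\cH{{\mathscr H}}
\def\cK{{\mathscr K}}
\def\cO{{\mathscr O}}
\def\db{\overline{\partial}}
\def\tG{\widetilde{\Gamma}}
\def\Prob{{\rm Prob}}
\def\ni{\noindent}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Finiteness of Fake Projective Spaces}
\vskip2mm
\centerline{\bf without Kazhdan's Property (T)}

\vskip6mm

Throughout, $X$ is a compact connected K\"ahler manifold of dimension $n\geqslant 2$. Its Euler-Poincar\'e characteristic is denoted by $e(X)$, and its canonical class in $H^2(X,\bR)$ by $K$.

\vskip2mm

\ni{\bf 1.} A {\it fake projective space} is a compact K\"ahler manifold, other than $\bP^n_{\bC}$, with the Betti numbers of $\bP^n_{\bC}$. The classification of fake projective planes starts from the fact that they are finite in number. Noether's formula gives $K^2=9$, so they are ball quotients [Y], and Mumford [Mu] deduced their finiteness. Prasad and Yeung [1], [2] arranged them in twenty eight classes, and Cartwright and Steger [CS] carried out the enumeration within these classes. Prasad and Yeung [PY] also showed that, in higher dimensions, an arithmetic ball quotient can be a fake projective space only if $n=4$, and they constructed examples.

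\vskip1mm

For $n>2$, the Betti numbers are not known to force a manifold with ample canonical bundle to be a ball quotient. The first question is therefore whether the fake projective spaces of a given dimension fall into finitely many deformation types. Fano manifolds do [KMM], so the problem is to bound $K^n$ when $K$ is ample. For $n\leqslant 4$ a bound follows from the Riemann-Roch theorem and the Miyaoka-Yau inequality. For $n\geqslant 5$ we know of no such bound.

We will obtain a bound in every dimension under one condition on the fundamental group, namely that it does not have Kazhdan's property (T). Every lattice in ${\rm PU}(n,1)$ satisfies this condition. We make no assumption on curvature, on the cotangent bundle, or on the universal cover, and the group need not be linear or residually finite. The bound is a special case of the following inequality of Bogomolov-Miyaoka-Yau type for the top Chern class.

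\vskip2mm

\ni{\bf Theorem 1.} {\it Assume that $h^{1,1}(X)=1$, that $K\ne 0$, and that $\pi_1(X)$ does not have property {\rm (T)}. Then the canonical bundle of $X$ is ample, and
$$K^n\ \leqslant\ (12n^2)^n\,(-1)^n e(X).$$
In particular, $(-1)^ne(X)>0$.}

\vskip2mm

\ni{\bf Theorem 2.} (i) {\it For each $n$, the fake projective spaces of dimension $n$ whose fundamental group does not have property {\rm (T)} fall into finitely many deformation types. There are none if $n$ is odd.}

(ii) {\it More generally, for each $n$ and each integer $e\ne 0$, there are only finitely many deformation types of $X$ such that $h^{1,1}(X)=1$, $e(X)=e$, and $\pi_1(X)$ does not have property {\rm (T)}.}

\vskip2mm

This is not a complete answer to the finiteness question. Our method says nothing about fake projective spaces whose fundamental group has property (T), and finite groups have this property.

\vskip2mm

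\ni{\bf 2.} We describe the closest earlier results. Gromov [G] proved that $(-1)^ne(X)>0$ if the K\"ahler form has a bounded primitive on the universal cover, and Li [L] refined this to a family of Chern number inequalities. Cao and Xavier [CX], and Jost and Zuo [JZ], proved $(-1)^ne(X)\geqslant 0$ if there is a primitive of linear growth. Their theorem applies to the manifolds of Theorem 1, but it does not give strict positivity or a bound for $K^n$. Sawin [Sa], using the theorem of Popa and Schnell [PS] on zeros of holomorphic one-forms, proved strict positivity for manifolds of general type which are finite over an abelian variety. A fake projective space, however, has no nonzero holomorphic one-form.

\vskip1mm

Here is the idea of the proof. If $Z\in |tK|$ is a smooth divisor, the numbers $\chi(\Omega^p_X(\log Z))$ are polynomials in $t$. We show that they alternate in sign with $p$ for every {\it real} $t\geqslant 0$. For small $t$, this and an identity of Libgober and Wood [LW] give the bound for $K^n$. When $t$ is small there is no such divisor on $X$. But the failure of property (T) provides a random divisor of class $tK$ on the universal cover, with a law invariant under the deck group, and the signs follow from an $L^2$-index computation for this divisor.

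The holomorphic map to a Hilbert space that we use comes from Mok [Mo] and Korevaar and Schoen [KS]; Reznikov [R] applied it to the second cohomology of K\"ahler groups. Twisting by real powers of a line bundle on the universal cover is an idea of [G], the dimension theory of random operators is due to Connes [C], and the random function in 5 below is the standard Gaussian analytic function of Fock space, cf.\,[HKPV].

\vskip2mm

\ni{\bf 3. Real powers of the canonical class.} In 3--11, $X$ is as in Theorem 1, $\Gamma=\pi_1(X)$, and $M$ is the universal cover of $X$. We write $dd^c=\frac{i}{2\pi}\partial\db$.

Since $\Gamma$ does not have property (T), there is an affine isometric action of $\Gamma$ on a separable real Hilbert space $H$, together with a nonconstant equivariant harmonic map $M\to H$ ([Mo], [KS]; see also [Sh]). The differential of this map is a harmonic one-form on $X$ with values in a flat orthogonal Hilbert bundle. By the K\"ahler identities its $(1,0)$-part, which is nonzero, is holomorphic and closed. Integrating, we get a nonconstant holomorphic map $f:M\to\cH:=H\otimes\bC$ such that
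$$f(\gamma x)=\pi(\gamma)f(x)+b(\gamma),$$
where $\pi$ is a unitary representation of $\Gamma$ and $b(\gamma)\in\cH$.

The form $dd^c\|f\|^2$ descends to a nonzero semipositive closed form on $X$. As $h^{1,1}(X)=1$, its class is a K\"ahler class, and $K$ is a nonzero multiple of this class. If the multiple were negative, $X$ would be Fano, hence simply connected, and $\Gamma$ would have property (T). So the canonical bundle is ample. We rescale $f$ so that $dd^c\|f\|^2$ represents $K$, and fix a K\"ahler form $\omega$ representing $K$. Then on $M$
$$\omega=dd^c\varphi,\qquad \varphi=\|f\|^2+\psi,$$
with $\psi$ smooth and $\Gamma$-invariant. We give $M$ the complete metric $\omega$.

\vskip1mm

Let $\tG$ be the set of pairs $g=(\gamma,h)$, where $\gamma\in\Gamma$ and $h$ is a holomorphic function on $M$ such that $\varphi\circ\gamma-\varphi=2\,{\rm Re}\,h$. For a given $\gamma$, these functions are
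$$h=\langle\pi(\gamma)f,\,b(\gamma)\rangle+\tfrac12\|b(\gamma)\|^2+ic,\qquad c\in\bR. \leqno(1)$$
With the product $(\gamma,h)(\gamma',h')=(\gamma\gamma',\,h\circ\gamma'+h')$, $\tG$ is a central extension of $\Gamma$ by $i\bR$. For $u\in\bR$, let $L^u$ be the line bundle $M\times\bC$ with the action
$$g(x,z)=(\gamma x,\,e^{uh(x)}z).$$
This action preserves the metric $|z|_0^2=|z|^2e^{-u\varphi(x)}$, whose Chern form is $u\omega$. We have $L^u\otimes L^{u'}=L^{u+u'}$.

\vskip2mm

\ni{\bf 4.} Define polynomials
$$P_i(u)=\int_X {\rm ch}(\Omega^i_X)\,e^{uK}\,{\rm td}(X),$$
with $P_i=0$ unless $0\leqslant i\leqslant n$. For $0\leqslant p\leqslant n$, put
$$q_p(t)=\sum_{i=0}^p(-1)^{n-i}\big[P_i((i-p)t)+P_{i-1}((i-p)t)\big].$$
We will see in 11 that $q_p(t)=(-1)^{n-p}\chi(\Omega_X^p(\log Z))$ if $Z\in|tK|$ is smooth.

\vskip2mm

\ni{\bf Proposition.} {\it We have $q_p(t)\geqslant 0$ for all real $t\geqslant 0$ and all $0\leqslant p\leqslant n$.}

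\vskip2mm

By continuity it suffices to treat $t>0$. We fix such a $t$ in 5--10. The letters $c$, $C$, $C_k$ denote positive constants which may depend on $t$ and on the choices made, but never on the random function $\sigma$ or on the parameters $\delta$ and $R$ below.

\vskip2mm

\ni{\bf 5. A random section of $L^t$.} Let $f_1,f_2,\dots$ be the coordinates of $f$ in an orthonormal basis of $\cH$. Let $\xi_\alpha$ be independent standard complex Gaussian variables, indexed by the finitely supported multi-indices $\alpha$. Put
$$\sigma=\sum_\alpha \xi_\alpha\,\frac{t^{|\alpha|/2}}{\sqrt{\alpha!}}\,f^\alpha .$$
The sum of the squared absolute values of the coefficients of the $\xi_\alpha$ is $e^{t\|f\|^2}$. So almost surely the series converges in $L^2_{\rm loc}$, and hence locally uniformly. Thus $\sigma$ is a centered Gaussian holomorphic function with covariance
$$\bE\,\sigma(x)\overline{\sigma(y)}=e^{t\langle f(x),f(y)\rangle}.$$
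By the mean value inequality and the Cauchy estimates, its $C^k$-norm on any compact set has finite moments of all orders.

We regard $\sigma$ as a section of $L^t$. From (1) we get
$$\langle f(\gamma x),f(\gamma y)\rangle=\langle f(x),f(y)\rangle+h(x)+\overline{h(y)}.$$
Therefore $g\sigma$ has the same covariance as $\sigma$, and {\it the law of $\sigma$ is invariant under $\tG$}.

The following lemma is a quantitative form of Bertini's theorem.

\vskip2mm

\ni{\bf Lemma.} {\it For every compact set $S\subset M$, there is a constant $C$ such that for all $\delta>0$,}
$$\Prob\big(\min_S\,(|\sigma|+|d\sigma|)\leqslant\delta\big)\leqslant C\delta .$$

\ni{\it Proof.} We may assume that $S$ is the closed unit ball of a coordinate chart, that norms are euclidean, and that $\delta\leqslant 1$. We use the following case of Yomdin's quantitative Sard theorem ([Yo]; [YC, Theorem 9.2]). If $w$ is a smooth map from the unit ball of $\bR^{2n}$ to $\bR^2$ whose $C^{2n}$-norm is at most $B$, with $B\geqslant 1$, then the set $\{w(x):\|dw(x)\|\leqslant\delta\}$ can be covered by $c(n)B/\delta$ discs of radius $\delta$.

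Write $\sigma=\xi_0+\sigma_1$, where $\xi_0$ is the term with $\alpha=0$. It is a constant function, and it is independent of $\sigma_1$. Let $B=1+\|\sigma_1\|_{C^{2n}(S)}$. If the event in question occurs, then $-\xi_0$ lies within distance $\delta$ of the set $\{\sigma_1(x):x\in S,\ |d\sigma_1(x)|\leqslant\delta\}$. Given $\sigma_1$, this confines $\xi_0$ to a set of area at most $CB\delta$. The density of $\xi_0$ is bounded and $\bE B<\infty$, so the lemma follows.

\vskip2mm

\ni{\bf 6. A metric in which $\sigma$ is bounded.} Fix a smooth compactly supported function $\chi_0\geqslant 0$ on $M$ with $\sum_\gamma\chi_0\circ\gamma^{-1}=1$. Fix a relatively compact open set $U$, with smooth boundary, which contains the support of $\chi_0$, and a relatively compact open set $U'$ which contains $\overline U$. Choose $x_0\in M$ and put
$$r=\sum_\gamma d(x_0,\gamma x_0)\,\chi_0\circ\gamma^{-1}.$$
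Then $r-d(x_0,\cdot)$ is bounded, and so is every derivative of $r$ of positive order. Choose $A>0$ such that $\sum_\gamma e^{-Ad(x_0,\gamma x_0)}<\infty$. For an integer $N\geqslant 1$, to be specified shortly, let
$$m_\gamma=1+\sup_{\gamma U'}|\sigma|_0,\qquad
\rho=\Big(\sum_\gamma m_\gamma^N\,e^{-A\,r\circ\gamma^{-1}}\Big)^{1/N}.$$
The $m_\gamma$ all have the same law, with finite moments. So the series converges locally uniformly for $\sigma$ in an invariant set of full measure, to which we restrict from now on. The function $\rho$ depends equivariantly on $\sigma$, and
$$\bE\sup_U\rho<\infty,\qquad \rho\geqslant c\,m_\gamma\ \text{ on }\gamma U,\qquad |\nabla^k\log\rho|\leqslant C_k/N\quad(k\geqslant 1), \leqno(2)$$
with $C_k$ independent of $N$. The first two assertions are clear. For the third, note that the derivatives of each term of the series are bounded by fixed multiples of that term. The same then holds for the sum $\rho^N$, so the derivatives of $\log\rho^N$ are bounded independently of $\sigma$ and $N$.

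\vskip1mm

From now on $L^u$ carries the random metric $\rho^{-u/t}|\cdot|_0$. Its Chern form is $u\omega'$, where $\omega'=\omega+\frac2t\,dd^c\log\rho$. We take $N$ so large that, for every $\sigma$,
$$\Big(1-\frac1{2n}\Big)\omega\leqslant\omega'\leqslant\Big(1+\frac1{2n}\Big)\omega. \leqno(3)$$

We call a random tensor {\it uniformly bounded} if it and each of its covariant derivatives are bounded on $M$ by constants independent of $\sigma$. By (2) and the Cauchy estimates, $\sigma$ and $\omega'$ are uniformly bounded. Multiplication by $\rho^{-u/t}$ is an isometry from the new metric on $L^u$ to the old one, and it changes $\db$ by a uniformly bounded term of order zero. In this way we regard all the $L^2$-spaces below as independent of $\sigma$.

\vskip2mm

\ni{\bf 7. Dimension, index and vanishing.} Let $E$ be a finite orthogonal sum of bundles $V\otimes L^u$, where the $V$ are pulled back from hermitian bundles on $X$. A {\it random operator} on $L^2(M,E)$ is a measurable, essentially bounded family of operators $T_\sigma$ such that $T_{g\sigma}=gT_\sigma g^{-1}$ almost surely for each $g\in\tG$. These operators form a von Neumann algebra. If $\Phi\subset M$ is a relatively compact Borel fundamental domain, then
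$$\tau(T)=\bE\ {\rm tr}(1_\Phi\,T_\sigma\,1_\Phi)$$
is a faithful normal semifinite trace on it, cf.\,[C]. The trace property comes from the invariance of the law of $\sigma$: in terms of Hilbert-Schmidt norms,
$$\tau(T^*T)=\sum_\gamma\bE\|1_{\gamma\Phi}T1_\Phi\|^2=\sum_\gamma\bE\|1_{\Phi}T1_{\gamma^{-1}\Phi}\|^2=\tau(TT^*).$$
The {\it dimension} of an equivariant random closed subspace is the trace of its orthogonal projection. It vanishes only if the subspace is almost surely zero. The same definitions apply to $\bigoplus_\gamma L^2(\gamma U,E)$, with the summand $\gamma=1$ in place of $\Phi$. By polar decomposition, if a random operator maps one such subspace injectively into another, then the dimension of the first is at most that of the second.

We will use two standard facts.

\vskip1mm

(a) {\it The index theorem.} Let $V$ be a holomorphic hermitian bundle on $X$. The operator $\db+\db^*$ on the $(0,*)$-forms with values in $V\otimes L^u$, taken with the metric $|\cdot|_0$, does not depend on $\sigma$. It has $\tau$-compact resolvent, and its $\tau$-index is
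$$\int_X{\rm ch}(V)\,e^{uK}\,{\rm td}(X).$$
This is the twisted form of Atiyah's $L^2$-index theorem, see [G, 2.3] and [Ma]. Since the resolvent is $\tau$-compact, a bounded random operator is a relatively $\tau$-compact perturbation. So the index of a finite direct sum of such operators is not changed by adding a bounded odd self-adjoint random operator [B].

\vskip1mm

(b) {\it Nakano vanishing.} For every $\sigma$, the $L^2$-Dolbeault complex of $\Omega^k_M\otimes L^u$, with its maximal domain, is exact in degree $l$ if $u>0$ and $k+l>n$, or if $u<0$ and $k+l<n$. Indeed, let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\omega'$ with respect to $\omega$. On $(k,l)$-forms, the curvature term of the Bochner-Kodaira-Nakano identity has the eigenvalues
$$2\pi u\Big(\sum_{i\in I\cap J}\lambda_i-\sum_{i\notin I\cup J}\lambda_i\Big),\qquad |I|=k,\ |J|=l.$$
By (3), the expression in parentheses differs from $k+l-n$ by at most $\frac12$. So in both cases the curvature term is at least $\pi|u|$. As $M$ is complete, exactness follows from [D, VIII, Theorem 4.5].

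\vskip2mm

\ni{\bf 8. The Koszul complex of the one-jet of $\sigma$.} Let $\cA=J^1(L^t)\otimes L^{-t}$, where $J^1$ denotes the bundle of holomorphic one-jets. There is an equivariant holomorphic exact sequence
$$0\to\Omega^1_M\to\cA\to\cO_M\to 0.$$
The Chern connection $\nabla$ of $L^t$ splits it smoothly, and we give $\cA=\cO_M\oplus\Omega^1_M$ the direct sum metric. The operator $\db$ of $\cA$ differs from that of the direct sum by a constant multiple of $\omega'$. The one-jet $j=(\sigma,\nabla\sigma)$ is a uniformly bounded holomorphic section of $\cA\otimes L^t$.

Fix a real number $a\notin\bZ$, and put
$$\cK^i=\Lambda^i\cA\otimes L^{(i-a)t},\qquad 0\leqslant i\leqslant n+1.$$
Exterior multiplication by $j$ makes $\cK^\bullet$ a complex of holomorphic bundles, which is exact wherever $j\ne 0$. Each term is an extension
$$0\to\Omega^i_M\otimes L^{(i-a)t}\to\cK^i\to\Omega^{i-1}_M\otimes L^{(i-a)t}\to 0. \leqno(4)$$

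Let $\cC$ be the total $L^2$-Dolbeault complex of $\cK^\bullet$. Thus $\cC^m$ is the sum, over $i+l=m$, of the spaces of square integrable $(0,l)$-forms with values in $\cK^i$, and the differential is $D=\db+(-1)^l j\wedge$, with its maximal domain. The operator $D$ differs from the direct sum of the operators $\db$ of the outer terms of (4) by a uniformly bounded term of order zero. In particular, its domain is the direct sum of their domains. Since $M$ is complete, $D+D^*$ is the self-adjoint extension of an elliptic operator. We call the elements of its kernel {\it harmonic}.

\vskip2mm

\ni{\bf 9. Lemma.} {\it Almost surely, $\cC$ has no nonzero harmonic element. Equivalently, every closed element of $\cC$ is a limit of exact ones.}

\vskip2mm

\ni{\it Proof.} Although $j$ almost surely has no zero, $|j|$ need not be bounded below on $M$. We will show that a harmonic element is determined by a small amount of data from the places where $|j|$ is small.

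Let $0<\delta<1$. Call $\gamma\in\Gamma$ {\it bad} if $\inf_{\gamma U}|j|<\delta$, and {\it good} otherwise. By (2), we have $|\sigma|+|d\sigma|\leqslant C\rho\,|j|$ on $U$. So if $1$ is bad, then either $\sup_U\rho>\delta^{-1/2}$, or $\inf_U(|\sigma|+|d\sigma|)\leqslant C\delta^{1/2}$. Markov's inequality and the lemma in 5 give
$$\Prob(1\text{ is bad})\leqslant C\delta^{1/2}. \leqno(5)$$

On the open set where $j\ne 0$, let $\eta_0$ be the pointwise adjoint of $(-1)^lj\wedge$, divided by $|j|^2$. Then $D\eta_0+\eta_0D=1+\nu$, where $\nu=\db\eta_0+\eta_0\db$ has order zero and raises $l$ by one. So $\nu^{n+1}=0$. As $D^2=0$, $\nu$ commutes with $D$. Therefore the bundle map $\eta=\eta_0(1+\nu)^{-1}$ satisfies
$$D\eta+\eta D=1.$$
Where $|j|\geqslant\delta$, we have $|\eta_0|\leqslant C\delta^{-1}$ and $|\nu|\leqslant C\delta^{-2}$, and hence $|\eta|\leqslant C\delta^{-2n-1}$.

Let $\chi=\sum_{\gamma\ {\rm good}}\chi_0\circ\gamma^{-1}$. Then $|j|\geqslant\delta$ on the support of $\chi$, while $1-\chi$ and $\db\chi$ are bounded and supported in the union of the bad translates of $U$. Let $v$ be harmonic. It is smooth and closed, and both $\chi\eta v$ and
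$$D(\chi\eta v)=\chi v+\db\chi\wedge\eta v$$
are square integrable. So the latter is orthogonal to $v$, and we obtain
$$\|v\|^2=\langle(1-\chi)v-\db\chi\wedge\eta v,\ v\rangle\leqslant C\delta^{-2n-1}\sum_{\gamma\ {\rm bad}}\|v\|^2_{L^2(\gamma U)}. \leqno(6)$$

Let $E$ be the bundle underlying $\cC$, and put $s=4n(2n+2)$. The coefficients of $D+D^*$ are uniformly bounded, so interior elliptic regularity gives the Sobolev estimate
$$\|v\|_{H^s(U)}\leqslant C\|v\|_{L^2(U')}.$$
For every integer $R\geqslant 1$, there is an orthogonal projection $Q$ of $L^2(U,E)$, of rank at most $CR^{2n}$, such that
$$\|w-Qw\|_{L^2(U)}\leqslant CR^{-s}\|w\|_{H^s(U)}\qquad\text{for all } w\in H^s(U,E).$$
For example, one can use piecewise polynomials of degree less than $s$ on grids of mesh $1/R$ in finitely many charts. We choose $Q$ independent of $\sigma$ and preserving each summand $V\otimes L^u$ of $E$. Then $Q$ commutes with the central subgroup $i\bR$ of $\tG$. So it has a well-defined translate $Q_\gamma$ on $L^2(\gamma U,E)$. By equivariance, the last two estimates hold on every translate, with the same constants.

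Suppose that $v$ is harmonic and that $Q_\gamma(v|_{\gamma U})=0$ for every bad $\gamma$. The translates of $U'$ have bounded overlap, so (6) gives
$$\|v\|^2\leqslant C\delta^{-2n-1}R^{-2s}\|v\|^2.$$
Take $R=\lceil\delta^{-1/(8n)}\rceil$. The factor on the right is then at most $C\delta$, so $v=0$ if $\delta$ is small. Thus, for small $\delta$, the random operator
$$v\mapsto\big(Q_\gamma(v|_{\gamma U})\big)_{\gamma\ {\rm bad}}$$
maps the harmonic space injectively into $\bigoplus_{\gamma\ {\rm bad}}{\rm im}\,Q_\gamma$. By (5), the dimension of this last space is
$$\Prob(1\text{ is bad})\cdot{\rm rank}\,Q\leqslant C\delta^{1/2}\delta^{-1/4}=C\delta^{1/4}.$$
Letting $\delta$ tend to $0$, we find that the harmonic space has dimension zero. This proves the lemma.

\vskip2mm

\ni{\bf 10. Proof of the proposition.} Let $\cC_+$ be the subcomplex of $\cC$ formed by the terms with $i>a$, and let $\cC_-=\cC/\cC_+$. By (4), each of these two complexes has a finite filtration whose graded pieces are the $L^2$-Dolbeault complexes of the bundles $\Omega^k_M\otimes L^{(i-a)t}$, $k\in\{i-1,i\}$, shifted by $i$. The filtrations are compatible with the domains. In total degree $m=i+l$ we have $m-1\leqslant k+l\leqslant m$. The exponent $(i-a)t$ is positive for $\cC_+$ and negative for $\cC_-$. So 7(b) shows that
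$$\cC_+\text{ is exact in degrees }m>n+1,\qquad \cC_-\text{ is exact in degrees }m<n.$$

Now let $v\in\cC_-^m$ be closed, with $m>n$. Regard $v$ as an element of $\cC^m$ by means of the orthogonal splitting. Then $Dv$ is a closed element of $\cC_+^{m+1}$, so $Dv=Dw$ for some $w\in\cC_+^m$. For $\sigma$ outside the null set of the lemma in 9, the closed element $v-w$ is a limit of exact elements of $\cC$. Projecting to $\cC_-$, we see that $v$ is a limit of exact elements of $\cC_-$.

Hence, almost surely, the harmonic space of $\cC_-$ is concentrated in degree $n$. So $(-1)^n$ times the index of $\cC_-$ is a dimension, and is nonnegative. We compute this index by 7(a), and obtain
$$\sum_{0\leqslant i<a}(-1)^{n-i}\big[P_i((i-a)t)+P_{i-1}((i-a)t)\big]\geqslant 0$$
for every $a\notin\bZ$. As $a$ decreases to $p$, the left side tends to $q_p(t)$. The proposition is proved.

\vskip2mm

\ni{\bf 11. Proof of Theorem 1.} Ampleness was shown in 3. For a projective manifold $Y$ of dimension $m\geqslant 1$, let $c_i(Y)$ denote the Chern classes of its {\it cotangent} bundle, and put $\epsilon_p(Y)=(-1)^{m-p}\chi(\Omega^p_Y)$. Then
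$$\sum_p\epsilon_p(Y)=c_m(Y),\qquad \sum_p\Big(p-\frac m2\Big)\epsilon_p(Y)=0,$$
$$12\sum_p\Big(p-\frac m2\Big)^2\epsilon_p(Y)=m\,c_m(Y)+2\,c_1(Y)c_{m-1}(Y). \leqno(7)$$
These are, respectively, the Gauss-Bonnet formula, a consequence of Serre duality, and the identity of Libgober and Wood [LW].

Put $a_k=c_{n-k}(X)K^k$, so that $a_0=(-1)^ne(X)$ and $a_n=K^n$. Let
$$F(t)=a_1+a_2t+\cdots+a_nt^{n-1}.$$
For a large integer $t$, let $Z\in|tK|$ be a smooth divisor. The conormal sequence of $Z$ gives
$$\chi(\Omega_Z^{p-1})=\sum_{i=0}^{p-1}(-1)^{p-1-i}\big[P_i((i-p+1)t)-P_i((i-p)t)\big].$$
Comparing this with the definition of $q_p$, we find that
$$q_p(t)=\epsilon_p(X)+\epsilon_{p-1}(Z)=(-1)^{n-p}\chi(\Omega^p_X(\log Z)).$$
The total Chern class of $\Omega^1_Z$ is the restriction of $c(\Omega^1_X)/(1-tK)$. Hence
$$c_{n-1}(Z)=tF(t),\qquad c_1(Z)c_{n-2}(Z)=(1+t)(F(t)-a_1).$$
We apply the three identities above to $X$ and to $Z$, writing $p-\frac n2=(p-1-\frac{n-1}2)+\frac12$ in the case of $Z$. This gives
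$$\sum_{p=0}^n q_p(t)=a_0+tF(t), \leqno(8)$$
$$12\sum_{p=0}^n\Big(p-\frac n2\Big)^2q_p(t)=na_0-2ta_1+\big(2+(n+4)t\big)F(t). \leqno(9)$$
Both sides of (8) and (9) are polynomials in $t$, so these identities hold for all real $t$.

\vskip1mm

Now let $t\geqslant 0$. By the proposition, all the $q_p(t)$ are nonnegative. Since $0\leqslant(p-\frac n2)^2\leqslant\frac{n^2}4$, (8) and (9) imply that $a_0\geqslant 0$ and that
$$0\leqslant na_0-2ta_1+\big(2+(n+4)t\big)F(t)\leqslant 3n^2\big(a_0+tF(t)\big). \leqno(10)$$
At $t=0$ this says that $-na_0\leqslant 2a_1\leqslant(3n^2-n)a_0$. Substituting these bounds for $a_1$ in (10), we get
$$\big(2+(n+4)t\big)F(t)\geqslant -n(1+t)a_0,$$
$$\big(2+(n+4)t-3n^2t\big)F(t)\leqslant(3n^2-n)(1+t)a_0.$$
Let $0\leqslant t\leqslant 1/(3n^2)$. The first inequality gives $F(t)\geqslant -na_0/2$. In the second, the coefficient of $F(t)$ is at least $1$, and the right side is at most $3n^2a_0$. Therefore
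$$|F(t)|\leqslant 3n^2a_0\qquad\text{for }\ 0\leqslant t\leqslant 1/(3n^2).$$
By Chebyshev's theorem, on an interval of length $T$, the maximum of the absolute value of a monic real polynomial of degree $d\geqslant 1$ is at least $2(T/4)^d$. The polynomial $F$ has degree $n-1$ and leading coefficient $K^n$. We conclude that
$$K^n\leqslant\tfrac12\,(12n^2)^{n-1}\cdot 3n^2a_0\leqslant(12n^2)^n(-1)^ne(X).$$

\vskip2mm

\ni{\bf 12. Proof of Theorem 2.} Let $X$ be as in (ii). Its fundamental group is infinite, because finite groups have property (T). If $K=0$, then by the Beauville-Bogomolov decomposition [Be], a finite \'etale cover of $X$ is the product of a simply connected manifold and a torus of positive dimension. This gives $e(X)=0$, contrary to the hypothesis. So Theorem 1 applies: the canonical bundle is ample, and $K^n\leqslant(12n^2)^n|e|$. Canonically polarized manifolds of given dimension and bounded $K^n$ have only finitely many Hilbert polynomials [KM], and those with a given Hilbert polynomial form a bounded family [Mat]. This proves (ii).

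A fake projective space has $b_2=1$, hence $h^{1,1}=1$, and it has $e(X)=n+1$. So the first assertion of (i) is a case of (ii). The second follows from the inequality $(-1)^ne(X)>0$ of Theorem 1.

\vskip2mm

\ni{\bf 13. Remark.} Theorem 1 applies to many manifolds which are not locally symmetric. For instance, by the Lefschetz theorem its hypotheses pass from $X$ to every smooth complete intersection of ample divisors in $X$ which has dimension at least three. The hypothesis $h^{1,1}(X)=1$ was used only in 3. The inequality holds whenever $K$ is ample and is the class of $dd^c\|f\|^2$ for some equivariant holomorphic map $f$ from $M$ to a Hilbert space. The constant is not optimal. For comparison, a ball quotient has $K^n=(n+1)^{n-1}(-1)^ne(X)$.

\vskip2mm

\ni{\bf 14. Remark.} Theorem 1 can also be read as a numerical criterion for property (T). If $h^{1,1}(X)=1$, $K$ is ample, and $K^n>(12n^2)^n(-1)^ne(X)$, then $\pi_1(X)$ has property (T). So if the fake projective spaces of some dimension should form infinitely many deformation types, then all but finitely many of these types have a Kazhdan fundamental group.

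\vskip7mm

\centerline{\bf References}
\vskip3mm

\ni[1] Prasad, G., Yeung, S.-K.: Fake projective planes. Invent.\,Math.\,{\bf 168}, 321--370 (2007).
\vskip1.5mm

\ni[2] Prasad, G., Yeung, S.-K.: Addendum to ``Fake projective planes''. Invent.\,Math.\,{\bf 182}, 213--227 (2010).
\vskip1.5mm

\ni[B] Breuer, M.: Fredholm theories in von Neumann algebras I, II. Math.\,Ann.\,{\bf 178}, 243--254 (1968); {\bf 180}, 313--325 (1969).
\vskip1.5mm

\ni[Be] Beauville, A.: Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle. J.\,Differential Geom.\,{\bf 18}, 755--782 (1983).
\vskip1.5mm

\ni[C] Connes, A.: Sur la th\'eorie non commutative de l'int\'egration. In: Alg\`ebres d'op\'erateurs, Lecture Notes in Math.\,{\bf 725}, 19--143. Springer (1979).
\vskip1.5mm

\ni[CS] Cartwright, D., Steger, T.: Enumeration of the 50 fake projective planes. C.\,R.\,Math.\,Acad.\,Sci.\,Paris {\bf 348}, 11--13 (2010).
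\vskip1.5mm

\ni[CX] Cao, J., Xavier, F.: K\"ahler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature. Math.\,Ann.\,{\bf 319}, 483--491 (2001).
\vskip1.5mm

\ni[D] Demailly, J.-P.: Complex analytic and differential geometry. Institut Fourier, Grenoble (2012).
\vskip1.5mm

\ni[G] Gromov, M.: K\"ahler hyperbolicity and $L_2$-Hodge theory. J.\,Differential Geom.\,{\bf 33}, 263--292 (1991).
\vskip1.5mm

\ni[HKPV] Hough, J.\,B., Krishnapur, M., Peres, Y., Vir\'ag, B.: Zeros of Gaussian analytic functions and determinantal point processes. University Lecture Series {\bf 51}, Amer.\,Math.\,Soc.\,(2009).
\vskip1.5mm

\ni[JZ] Jost, J., Zuo, K.: Vanishing theorems for $L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and applications in algebraic geometry. Comm.\,Anal.\,Geom.\,{\bf 8}, 1--30 (2000).
\vskip1.5mm

\ni[KM] Koll\'ar, J., Matsusaka, T.: Riemann-Roch type inequalities. Amer.\,J.\,Math.\,{\bf 105}, 229--252 (1983).
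\vskip1.5mm

\ni[KMM] Koll\'ar, J., Miyaoka, Y., Mori, S.: Rational connectedness and boundedness of Fano manifolds. J.\,Differential Geom.\,{\bf 36}, 765--779 (1992).
\vskip1.5mm

\ni[KS] Korevaar, N., Schoen, R.: Global existence theorems for harmonic maps to non-locally compact spaces. Comm.\,Anal.\,Geom.\,{\bf 5}, 333--387 (1997).
\vskip1.5mm

\ni[L] Li, P.: K\"ahler hyperbolic manifolds and Chern number inequalities. Trans.\,Amer.\,Math.\,Soc.\,{\bf 372}, 6853--6868 (2019).
\vskip1.5mm

\ni[LW] Libgober, A., Wood, J.: Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types. J.\,Differential Geom.\,{\bf 32}, 139--154 (1990).
\vskip1.5mm

\ni[Ma] Mathai, V.: $K$-theory of twisted group $C^*$-algebras and positive scalar curvature. Contemp.\,Math.\,{\bf 231}, 203--225 (1999).
\vskip1.5mm

\ni[Mat] Matsusaka, T.: Polarized varieties with a given Hilbert polynomial. Amer.\,J.\,Math.\,{\bf 94}, 1027--1077 (1972).
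\vskip1.5mm

\ni[Mo] Mok, N.: Harmonic forms with values in locally constant Hilbert bundles. J.\,Fourier Anal.\,Appl., Special Issue, 433--453 (1995).
\vskip1.5mm

\ni[Mu] Mumford, D.: An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$. Amer.\,J.\,Math.\,{\bf 101}, 233--244 (1979).
\vskip1.5mm

\ni[PS] Popa, M., Schnell, C.: Kodaira dimension and zeros of holomorphic one-forms. Ann.\,of Math.\,{\bf 179}, 1109--1120 (2014).
\vskip1.5mm

\ni[PY] Prasad, G., Yeung, S.-K.: Arithmetic fake projective spaces and arithmetic fake Grassmannians. Amer.\,J.\,Math.\,{\bf 131}, 379--407 (2009).
\vskip1.5mm

\ni[R] Reznikov, A.: Structure of K\"ahler groups, I: second cohomology. arXiv:math/9903023 (1999).
\vskip1.5mm

\ni[Sa] Sawin, W.: Appendix to Debarre, O., Jiang, Z., Lahoz, M.: Rational cohomology tori. Geom.\,Topol.\,{\bf 21}, 1095--1130 (2017).
\vskip1.5mm

\ni[Sh] Shalom, Y.: Rigidity of commensurators and irreducible lattices. Invent.\,Math.\,{\bf 141}, 1--54 (2000).
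\vskip1.5mm

\ni[Y] Yau, S.-T.: Calabi's conjecture and some new results in algebraic geometry. Proc.\,Nat.\,Acad.\,Sci.\,USA {\bf 74}, 1798--1799 (1977).
\vskip1.5mm

\ni[YC] Yomdin, Y., Comte, G.: Tame geometry with application in smooth analysis. Lecture Notes in Math.\,{\bf 1834}, Springer (2004).
\vskip1.5mm

\ni[Yo] Yomdin, Y.: The geometry of critical and near-critical values of differentiable mappings. Math.\,Ann.\,{\bf 264}, 495--515 (1983).

\end{document}
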